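\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\O{{\mathcal O}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\J{{\mathcal J}}
\def\T{{\mathcal T}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1.}}

\title[The preimages question for surfaces]{The preimages question for endomorphisms of projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37P55, 14G05, 14J29}
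\keywords{arithmetic dynamics, iterated preimages, rational points, big cotangent bundle}

\begin{document}
\maketitle

\begin{abstract}
We settle in dimension two a question of Matsuzawa, Meng, Shibata and Zhang on iterated preimages of invariant subvarieties. If $f$ is a surjective endomorphism of a projective surface over a number field and $Y$ is an invariant closed subset, then the points of bounded degree whose orbits reach $Y$ do so in a bounded number of steps.
\end{abstract}

\section{Introduction}

\subsection{Historical background.}
Let $f$ be an endomorphism of $\P^N$ of degree at least two over a number field $K$. By Northcott's theorem \cite{No50}, a fixed point of $f$ has only finitely many $K$-rational iterated preimages. If the fixed point is replaced by a closed set $Y$ of positive dimension with $f(Y)\subset Y$, the preimages no longer have bounded height. Matsuzawa, Meng, Shibata and Zhang \cite{MMSZ} asked whether the tower
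$$Y(K)\subset f^{-1}(Y)(K)\subset f^{-2}(Y)(K)\subset\cdots$$
stabilizes all the same, for any surjective endomorphism of a projective variety. This is known as the preimages question.

In 2023, Bell, Matsuzawa and Satriano \cite{BMS23} gave a positive answer for \'etale maps, and for the diagonal of a product $g\times g$ on the square of a curve. They also showed that the answer is negative over $p$-adic fields and for non-projective varieties. Matsuzawa and Sano \cite{MS23} treated all endomorphisms of $\P^1\times\P^1$. They also obtained the version for points of bounded degree when $f$ is \'etale or $\dim Y=0$. Zhong \cite{Zh23} answered the question for $(\P^1)^n$.

The proofs for ramified maps use the product structure to reduce to dynamics in one variable. To our knowledge, the question was open for invariant curves in $\P^2$.

\subsection{Statement of main results.}
We consider the question in its original, stronger form.

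\begin{question}\cite[Question 8.4(1)]{MMSZ}\label{qu}
Let $f$ be a surjective endomorphism of a projective variety $X$ over a number field $K$, let $Y\subset X$ be closed with $f(Y)\subset Y$, and let $D\geq1$. Is there an $s_0$ such that
$$\big(f^{-s-1}(Y)\smallsetminus f^{-s}(Y)\big)(K')=\emptyset$$
for all $s\geq s_0$ and all extensions $K'/K$ of degree at most $D$?
\end{question}

\begin{thm}\label{thm:main}
Question \ref{qu} has a positive answer whenever $\dim X\leq2$.
\end{thm}

The theorem is unconditional, and it puts no restriction on the singularities of $X$ or on the map $f$. The bound $s_0$ is not effective. We do not settle the question in dimension three or more.

The main geometric input is a way of passing from general type to a big cotangent bundle. It holds over $k=\overline\Q$, and the same proof works over any algebraically closed field of characteristic zero.

\begin{thm}\label{thm:big}
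Let $f$ be a polarized endomorphism of a normal projective surface $X$, and let $Z\to X$ be a finite cover with $Z$ of general type. Then there is an integer $m$ with the following property. Let $\pi:S\to X$ be a surjective morphism from a smooth projective surface. If there are integers $m\leq n_1<\dots<n_m$ such that each $f^{n_t}\circ\pi$ factors through a rational map $S\dashrightarrow Z$, then $\Omega^1_S$ is big.
\end{thm}

\subsection{Proof strategy.}
A counterexample to Theorem \ref{thm:main} gives a tower of curves $\cdots\to V_1\to V_0\to Y$, each with infinitely many points of bounded degree. The extraction of such a tower, and the use of reduction modulo a prime, follow \cite{BMS23,MS23}. We show that $f$ is then polarized, that the degrees of the $V_j$ tend to infinity, and that few $p$-adic points lift through the whole tower (Proposition \ref{prop:tower}). It follows that the $V_j$ are rational, that $f$ is not parabolic, and that $f$ preserves no web of curves. In one variable, the link between towers of low genus and parabolic orbifolds was studied by Pakovich \cite{Pa20}.

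The fibres of $V_{j+l}\to V_j$ sweep out curves of bounded genus in the surface $\{f^l(x)=f^l(x')\}$. Theorem \ref{thm:big} and a theorem of Bogomolov show that the covers of $X$ arising in this way are not of general type. We then show that they split after pulling back by an iterate of $f$ (Proposition \ref{prop:split}). This step computes intersection numbers on all blow-ups of $X$ at once, in the manner of \cite{BFJ08}.

Finally, the splittings yield an infinite group of symmetries of the tower of iterates. We prove that this group acts on a single cover of $X$, where it forces $f$ to be parabolic or to preserve a web. This is the desired contradiction.

\section{Preliminaries}

\subsection{Conventions and intersection numbers.}
Varieties are over $k=\overline\Q$ unless a number field is named. A \emph{cover} is a finite surjective morphism of normal projective varieties, and genus means geometric genus. A surjective endomorphism $f$ of a projective variety is finite. It is \emph{polarized} if $f^*H\equiv dH$ for a very ample $H$ and an integer $d\geq2$. Pullbacks of $H$ to varieties over $X$ are also written $H$.

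On a normal surface we use Mumford's intersection pairing on Weil divisors \cite{Mu61}. Two distinct curves that meet have positive intersection number. By the Hodge index theorem,
$$\|x\|^2=2(x\cdot H)^2/H^2-x^2$$
defines a Euclidean norm on numerical classes, on $X$ and on every blow-up of $X$. We have $|x\cdot y|\leq\|x\|\,\|y\|$, and $\|x\|=O(x\cdot H)$ for nef $x$. We also use Siu's inequality \cite[Theorem 2.2.15]{La04}: if $P,A$ are nef on a surface and $P^2>2P\cdot A$, then $P-A$ is big.

\subsection{Results on curves.}
We need four classical statements.

\begin{lem}[Castelnuovo {\cite[Theorem 3.11.3]{St09}}]\label{lem:cast}
Let $C\to C_1$ and $C\to C_2$ be maps of curves of degrees $n_1,n_2$ with $k(C)=k(C_1)k(C_2)$. Then $g(C)\leq n_1g(C_1)+n_2g(C_2)+(n_1-1)(n_2-1)$.
\end{lem}

\begin{thm}[Faltings, Frey \cite{Fr94}]\label{thm:frey}
A geometrically irreducible curve over a number field with infinitely many points of degree at most $D$ has geometric gonality at most $2D$.
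\end{thm}

\begin{thm}[Bogomolov \cite{Bo77,De79}]\label{thm:bog}
On a smooth projective surface $S$ with $\Omega^1_S$ big, the curves of genus at most a given $\gamma$ have bounded degree.
\end{thm}

\begin{rmk}
This is often stated under the hypothesis $c_1^2>c_2$, which serves only to make $\Omega^1_S$ big. Indeed, for $A$ ample, a nonzero section of $\mathrm{Sym}^n\Omega^1_S(-A)$ vanishes along every curve of genus at most $\gamma$ and degree greater than $n(2\gamma-2)$. Apart from finitely many, these curves lift to leaves of finitely many foliated surfaces. Such leaves have bounded degree by Jouanolou's theorem \cite{Jo78}.
\end{rmk}

\begin{thm}[Miyaoka--Mori \cite{MM86}]\label{thm:mm}
Let $H$ be a big and base point free divisor on a smooth projective surface $S$, with $K_S\cdot H<0$. Through a general point of $S$ there is a rational curve $\Gamma$ with $H\cdot\Gamma\leq4H^2/(-K_S\cdot H)$.
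\end{thm}

\subsection{Ramification in the tower of iterates.}\label{sec:fields}
Let $f$ be a polarized endomorphism of a normal projective variety $X$ of dimension $N\in\{1,2\}$. Put $L_0=k(X)$. Extend $f^*$ to an automorphism of an algebraic closure $\overline L$, and call its inverse $\sigma$. The fields $L_i=\sigma^iL_0$, $i\in\Z$, increase, and we write $L_\infty$ for their union. Each $L_i$ is the field of a generic point $\xi_i$ of $X$, with $f(\xi_{i+1})=\xi_i$.

The letter $M$ always denotes a subfield of $\overline L$ that is a finite extension of some $L_i$. If $Z\to X$ is the cover given by $M/L_i$, put
$$\kappa(M)=d^{-i}\,\frac{K_Z\cdot H^{N-1}}{[M:L_i]}.$$
This does not depend on $i$. We have $\kappa(\sigma M)=\kappa(M)/d$, and $\kappa$ is invariant under automorphisms of $\overline L$ that fix some $L_i$ pointwise.

For $M\subset M'$, the difference $\kappa(M')-\kappa(M)$ is the normalized degree of the ramification divisor, so it is nonnegative. If $M_0\subset M_1\cap M_2$, the different of $M_1M_2/M_2$ divides that of $M_1/M_0$. Hence
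\begin{equation}\label{eq:sub}
\kappa(M_1M_2)-\kappa(M_2)\leq\kappa(M_1)-\kappa(M_0).
\end{equation}
Since $\kappa(L_i)\to0$, the limit $\delta(M)=\lim_i\kappa(ML_i)$ exists and satisfies
\begin{equation}\label{eq:delta}
\max\{0,\kappa(M)\}\leq\delta(M)\leq\kappa(M)-\kappa(L_i)\qquad\text{if }L_i\subset M.
\end{equation}
The function $\delta$ is monotone and depends only on $ML_\infty$. By \eqref{eq:sub}, $\delta(M_1M_2)\leq\delta(M_1)+\delta(M_2)$. Moreover $\delta(\sigma M)=\delta(M)/d$, and $\delta$ is invariant under automorphisms that stabilize $L_\infty$ and fix some $L_i$ pointwise.

Let $\Lambda$ be the union of the fields $M$ with $\delta(M)=0$. It is a $\sigma$-stable Galois extension of $L_\infty$, and $\kappa(M)\leq0$ for all $M\subset\Lambda$. It does not change if we change $H$ or replace $f$ by an iterate.

Let $N_i$ be the largest Galois extension of $L_i$ in $\Lambda$. Then $N_i=\sigma^iN_0\subset N_{i+1}$. For large $i$, the conjugates of a given element over $L_i$ are its conjugates over $L_\infty$. Therefore $\Lambda=\bigcup_iN_i$.

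\begin{defn}
We call $f$ \emph{parabolic} if $N_0=\Lambda$. For $N=2$, we say that $f$ \emph{preserves a web} if there is an irreducible one-parameter algebraic family of distinct irreducible curves in $X$ such that some iterate of $f$ maps infinitely many members onto members.
\end{defn}

\begin{lem}\label{lem:par}
The map $f$ is parabolic in each of the following cases:
\begin{enumerate}
\item[(i)] $\sup\{\kappa(M):M\subset N_0\}=0$;
\item[(ii)] the ramification divisor of $f$ is supported on a reduced divisor $R$ with $f^{-1}(R)\subset R$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $L_0\subset M'\subset\Lambda$ and $g\in\Gal(\overline L/L_0)$. Let $M\subset N_0$ be Galois over $L_0$. By \eqref{eq:sub},
$$\kappa(g(M')ML_i)-\kappa(ML_i)\leq\kappa(g(M')M)-\kappa(M)=\kappa(M'M)-\kappa(M)\leq-\kappa(M).$$
Letting $i\to\infty$ gives $\delta(gM')\leq-\kappa(M)$. Thus $\delta(gM')=0$, and $\Lambda/L_0$ is Galois.

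(ii) Here $f^{-1}(R)=R=f(R)$. If $M$ is a conjugate of $L_j$ over $L_0$, each extension $ML_i/L_i$ is unramified in codimension one outside $R$. So $\delta(M)=0$. Hence $L_\infty\subset N_0$, and (i) applies.
\end{proof}

\section{Proof of Theorem \ref{thm:big}}

We begin with a form of the algebraic Morse inequality (compare \cite[Section 2.2]{La04}).

\begin{lem}\label{lem:morse}
Let $\mathcal L,\mathcal B,\eta$ be semiample $\Q$-divisors on a smooth projective threefold, and let $E$ be an effective $\Q$-divisor with $\mathcal B\sim_\Q\eta+E$. Then
$$\vol(\mathcal L-E)\geq\mathcal L^3-3(\mathcal L+\eta)^2\cdot E.$$
\end{lem}

\begin{proof}
After scaling, all four divisors are integral and the first three are base point free. We have
$$h^0(n\mathcal L)-h^0(n\mathcal L-nE)\leq\sum_{i<n}h^0(E,n\mathcal L-iE).$$
Multiplying by general sections of $i\mathcal B$ and $(n-i)\eta$ bounds each term by $h^0(E,n(\mathcal L+\eta))=\frac{n^2}{2}(\mathcal L+\eta)^2\cdot E+O(n)$.
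\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:big}]
The conclusion is birationally invariant, so we may blow up $S$ freely. Let $W$ be a resolution of $Z$, and let $\pi_t:S\to W$ lift $f^{n_t}\circ\pi$. Then $\pi_t^*H\equiv d^{n_t}H$. Put $h=H^2$, computed on $S$. Implied constants do not depend on $S$, $m$ or the $n_t$. Fix a rational number $c\in(0,1)$ such that $K_W-2cH$ is big.

\step{Step I} \emph{Comparing cotangent bundles.}
Choose algebraically independent functions $x=s_1/s_0$ and $y=s_2/s_0$ with $s_i\in H^0(X,H)$. Then $dx$ and $dy$ are sections of $\Omega^1_S(2H)$. Choose a divisor $A$ on $W$ and finitely many rational forms $\omega_l$ that generate $\Omega^1_W(A)$. Write
$$\pi_t^*\omega_l=\alpha_{tl}\,dx+\beta_{tl}\,dy.$$
After blowing up, the functions $\alpha_{tl},\beta_{tl}$ with $t$ fixed generate an invertible sheaf $\O_S(B_t)$. The divisor $B_t$ is base point free.

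The Jacobian matrix of $f^{n_t}$ in the coordinates $x,y$ is a product of pullbacks of one fixed matrix by the maps $f^i$, $i<n_t$. Hence $B_t\leq\pi_t^*\Pi+\sum_{i<n_t}\pi^*f^{i*}\Pi'$ for fixed Cartier divisors $\Pi$ on $W$ and $\Pi'$ on $X$. With the Hodge index theorem, this gives
\begin{equation}\label{eq:B}
B_t\cdot H=O(d^{n_t}h),\qquad B_t^2=O(d^{2n_t}h).
\end{equation}
Put $T_t=B_t-\pi_t^*A$. Then $\pi_t^*\Omega^1_W\subset\O(T_t)\,dx\oplus\O(T_t)\,dy$. Taking determinants shows that $2T_t-\pi_t^*K_W$ is linearly equivalent to an effective divisor. So $T_t-cd^{n_t}H$ is pseudo-effective.

The basis $dx,dy$ identifies $\P(\Omega^1_S)$ birationally with $S\times\P^1$. Let $(u:v)$ be the coordinates on $\P^1$, and let $F$ be the class of a fibre over $\P^1$. The sections $\alpha_{tl}u+\beta_{tl}v$ of $B_t+F$ have a base ideal $\mathcal I_t$. Its zero locus has codimension at least two, because the $\alpha_{tl},\beta_{tl}$ have no common zero as sections of $B_t$ and $\pi_t$ is dominant.

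Let $\Sigma$ be a smooth model dominating $S\times\P^1$ and $\P(\Omega^1_S)$ on which each $\mathcal I_t$ becomes $\O(-E_t)$. Let $\zeta$ be the tautological class of $\P(\Omega^1_S)$. The images in $\O(\zeta)$ of $\O(-2H)\langle dx,dy\rangle$ and of $\pi_t^*\Omega^1_W$ are line bundles of classes $F-2H$ and $T_t+F-E_t$. Put
$$r_t=d^{-n_t},\quad r=\sum r_t\leq2/m,\quad E=\sum r_tE_t,\quad B=\sum r_tB_t,\quad b=cm-2.$$
Adding up the inclusions with weights $1$ and $r_t$, we find that
$$(1+r)\zeta-(bH+F-E)$$
is pseudo-effective. It remains to show that $bH+F-E$ is big when $m$ is large.

\step{Step II} \emph{The bound $-F\cdot E^2=O(mh)$.}
We compute on the fibre of $\Sigma$ over a general point $(u:v)$, which is a blow-up of $S$. The restriction of $\mathcal I_t$ to $S\times\{(u:v)\}$ has finitely many zeros. At each zero, some pair $(\alpha_{tl},\beta_{tl})$ does not vanish. By Bertini's theorem the curve $\alpha_{tl}u+\beta_{tl}v=0$ is smooth there. So the ideal has the form $(z_1,z_2^e)$ in local coordinates.

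Consequently $E_t$ restricts to a sum of total transforms of exceptional curves over distinct, possibly infinitely near, points, each with coefficient one. These classes are orthogonal and have square $-1$. Hence
$$-F\cdot E_s\cdot E_t\leq\min\{-F\cdot E_s^2,\,-F\cdot E_t^2\}\leq\min\{B_s^2,B_t^2\},$$
where the last inequality holds because $B_t+F-E_t$ is nef. By \eqref{eq:B},
$$-F\cdot E^2=O\Big(h\sum_{s,t}d^{-|n_s-n_t|}\Big)=O(mh).$$

\step{Step III} \emph{The volume.}
Assume $b>0$. Apply Lemma \ref{lem:morse} with $\mathcal L=bH+F$, $\mathcal B=B+rF$ and $\eta=\mathcal B-E$. Since $F^2=0$ and $E$ is exceptional over $S$ on a general fibre,
$$(\mathcal L+\eta)^2\cdot E=-2F\cdot E^2+(bH+\eta)^2\cdot E.$$
The classes $H,\eta,\mathcal B$ are nef and $\mathcal B-\eta$ is effective. So, by \eqref{eq:B} and the Hodge index theorem,
$$(bH+\eta)^2\cdot E\leq(bH+\mathcal B)^3=3r(bH+B)^2=O(rm^2h)=O(mh).$$
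Thus $\vol(bH+F-E)\geq3(cm-2)^2h-O(mh)$, which is positive for large $m$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Call a pair $(X,f)$ \emph{bad} if $X$ is a projective variety over $k$ of dimension at most two, $f$ is a surjective endomorphism, and Question \ref{qu} has a negative answer for some $Y$, $D$ and number field of definition $K$. A negative answer persists when $K$ is enlarged. A counterexample to Theorem \ref{thm:main} gives a bad pair, by passing to an iterate and a geometric component.

\begin{rmk}\label{rmk:lift}
Let $(X,f)$ be bad. Let $\pi:X'\to X$ be surjective and generically finite, and let $f'$ be a surjective endomorphism of the projective variety $X'$ with $\pi f'=f^a\pi$. Then $(X',f')$ is bad, with invariant set $\pi^{-1}(Y)$, because points of bounded degree lift to points of bounded degree. In particular, iterates and normalizations of bad pairs are bad.
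\end{rmk}

\begin{prop}\label{prop:tower}
Let $(X,f)$ be bad, with $X$ normal. After replacing $f$ by an iterate and enlarging $K$, the following holds. The variety $X$ is a surface, $f$ is polarized, and there are distinct geometrically irreducible curves $V_0,V_1,\dots$ over $K$ with $f(V_{j+1})=V_j$. Their normalizations $C_j$ and their degrees $e_j=H\cdot V_j$ satisfy:
\begin{enumerate}
\item[(i)] $V_j^2>0$, $e_j\to\infty$, and $\deg(C_j\to C_0)=d^je_j/e_0$;
\item[(ii)] $C_j$ has genus at most one;
\item[(iii)] for almost all places $v$, the reductions of the $V_j$ modulo $v$ pairwise have no common component;
\item[(iv)] for almost all $v$ and every finite extension $E/K_v$, the image of $\varprojlim C_j(E)$ in $C_0(E)$ is finite, and it is nonempty if $E$ is large enough.
\end{enumerate}
\end{prop}

\begin{proof}
An orbit meets $Y$ if and only if it meets $\bigcap_nf^n(Y)$, and $f$ permutes the components of this set. So we may assume that $Y$ is irreducible and $f(Y)=Y$. For almost all $v$, the map $f$ extends to a finite endomorphism of a projective model $\mathcal X$ at $v$. We consider only such $v$.

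\step{Step I} \emph{A local obstruction.}
Let $E/K_v$ be finite, with uniformizer $\varpi$, and let $z\in\bigcap_nf^n(X(E))$. The image of $z$ in each finite set $\mathcal X(\O_E/\varpi^a)$ is periodic. So $z$ is a limit of points $f^n(z)$ with $n\to\infty$. Therefore
\begin{equation}\label{eq:local}
f^{-1}(Y)\cap\bigcap_nf^n(X(E))\subset Y.
\end{equation}
If $E$ contains all extensions of $K_v$ of degree at most $D$, then $X(E)$ contains all points of degree at most $D$ over $K$.

\step{Step II} \emph{The tower.}
Let $A_j$ be the set of points of $f^{-1}(Y)\smallsetminus Y$ that have a preimage under $f^j$ of degree at most $D$. These sets are nonempty and decreasing, and their intersection is empty by \eqref{eq:local}. So each $A_j$ is infinite. Thus $Y$ is a curve and $X$ is a surface.

K\"onig's lemma now gives irreducible curves $V_j$, each with infinitely many points of degree at most $D$, such that $f(V_{j+1})=V_j$, $f(V_0)=Y$ and $V_0\neq Y$. They are distinct. Their fields of definition increase and have degree at most $D$, so we may assume they equal $K$.

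For $E$ as at the end of Step I, the compact sets $C_j(E)$ are nonempty, and so is their inverse limit. For any $E$, the image of this limit in $V_0$ lies in $V_0\cap Y$ by \eqref{eq:local}. This proves (iv), and it shows that $V_0$ meets $Y$.

If the reductions of $V_j$ and $V_{j'}$, $j<j'$, share a component, then applying $f^{j'}$ shows that those of $Y$ and $V_0$ do. This happens for only finitely many $v$, which proves (iii).

\step{Step III} \emph{Polarization.}
Write $f_*Y=dY$. The map $f_*$ is bijective on numerical classes and multiplies the intersection form by $\deg f$. Since $f^{j+1}_*V_j$ is a positive multiple of $Y$, each $V_j$ is numerically a positive multiple of $Y$. As $V_0\cdot Y>0$, we get $Y^2>0$, $V_j^2>0$ and $\deg f=d^2$. Also $d\geq2$, since $f^{-1}(Y)\neq Y$.

The isometry $f^*/d$ fixes $Y$, so it generates a relatively compact group, and the closure of this group preserves the ample cone. Averaging gives an ample class fixed by $f^*/d$. The fixed space is rational, so $f$ is polarized.

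The degree formula in (i) follows from the projection formula. Over a finite field there are only finitely many curves of bounded degree, so (iii) gives $e_j\to\infty$.

\step{Step IV} \emph{The genus.}
By Theorem \ref{thm:frey}, $C_j$ has a nonconstant function of degree at most $2D$. Together with a general linear combination of affine coordinates, which has degree at most $e_j$, it generates $k(C_j)$. So $g(C_j)\leq2De_j$ by Lemma \ref{lem:cast}. If some $C_i$ had genus at least two, the Riemann--Hurwitz formula would give $g(C_j)\geq d^{j-i}e_j/e_i$. This is impossible for large $j$.
\end{proof}

In the next four lemmas, $(X,f)$ is any bad pair for which the conclusion of Proposition \ref{prop:tower} holds.

\begin{lem}\label{lem:closure}
For every $i$ there is a $j>i$ such that the Galois closure of $C_j\to C_i$ has genus at least two. In particular, every $C_j$ is rational.
\end{lem}

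\begin{proof}
Suppose that all these Galois closures $\widetilde C_j$ have genus at most one. We first choose a cover $C'_i\to C_i$, and let $C'_j$ be the curve with function field $k(C'_i)k(C_j)$.

If some $\widetilde C_j$ has genus one, take it as $C'_i$. Then all the $C'_j$ have genus one.

Otherwise the groups $\Gal(\widetilde C_j/C_i)$ are subgroups of $\mathrm{PGL}_2(k)$ of unbounded order, so they are cyclic or dihedral. Take the cover $C'_i$ given by an open procyclic subgroup of their inverse limit. Then the $C'_j$ are rational, and the nontrivial maps $C'_j\to C'_i$ are cyclic and branched over the same two points.

The degree of $C'_j\to C_j$ is eventually constant. So the tower $(C'_j)$ is defined over a number field, and $\varprojlim C'_j(E)\neq\emptyset$ for large $E$. Fix a place $v$ as in (iii) and (iv), of residue characteristic $p>d^2$, such that $f$ is \'etale at the generic points of the special fibre of $\mathcal X$. The degrees of the maps $C'_{j+1}\to C'_j$ are prime to $p$. We show that for large $E$, infinitely many points of $C'_i(E)$ lift to every $C'_j(E)$. By compactness this contradicts (iv).

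\step{Case I} \emph{The $C'_j$ have genus one.}
Take a compatible system of $E$-points as origins. The maps $C'_j\to C'_i$ are then isogenies of degree prime to $p$. Their images on $E$-points all contain any given open pro-$p$ subgroup of $C'_i(E)$.

\step{Case II} \emph{The $C'_j$ are rational.}
Choose coordinates over $E$ with $t_{j-1}=a_jt_j^{m_j}$. Extend $v$ to a valuation $w$ of $\bigcup_jE(C'_j)$ that is centred at the generic point of a component of the reduction of $V_0$. It is then centred at such a point for every $V_j$.

By (iii), $f$ is \'etale at all but finitely many of these centres. So $w$ is unramified in $E(C_{j+1})/E(C_j)$ for large $j$, and its value group is discrete. After enlarging $E$, we can rescale the $t_j$ so that $w(t_j)=0$ for all $j$. The $a_j$ are then units.

Now each map $t\mapsto a_jt^{m_j}$ sends every residue disc in $\O_E^*$ onto another one. There are only finitely many such discs, so some disc lifts through the whole tower.

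\smallskip
For the last assertion, note that if $C_i$ has genus one, then all the maps $C_j\to C_i$ are unramified.
\end{proof}

\begin{lem}\label{lem:notpar}
The map $f$ is not parabolic.
\end{lem}

\begin{proof}
Suppose it is. Fix $j$, and let $M\subset\Lambda$ be the Galois closure of $L_j/L_0$. For $i\geq j$, let $Z\to X$ be the cover given by $ML_i/L_i$. Since $\kappa(ML_i)\leq0$, its branch divisor has degree bounded independently of $i$. By purity of the branch locus, $Z\to X$ is \'etale outside a member of $|aH|$, with $a$ independent of $i$.

For large $i$ this member does not contain $V_i$, because $e_i\to\infty$. So a curve $\Gamma\subset Z$ above $V_i$ has genus $O(e_i)$.

The cover of $X$ given by $M/L_0$ is Galois. Hence the image of $\Gamma$ in it has a function field that is normal over $k(C_0)$ and contains $k(C_j)$. So $\Gamma$ dominates the Galois closure $\widetilde C_j$ of $C_j\to C_0$, with degree at least a constant times $d^ie_i$. Letting $i\to\infty$ gives $g(\widetilde C_j)\leq1$. This holds for every $j$, contrary to Lemma \ref{lem:closure}.
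\end{proof}

\begin{lem}\label{lem:noweb}
The map $f$ does not preserve a web.
\end{lem}

\begin{proof}
Suppose it preserves a web, parametrized birationally by a smooth projective curve $B$. An iterate $f^a$ induces an endomorphism $g$ of $B$, and $f^a\times g$ preserves the incidence surface in $X\times B$. Apply Remark \ref{rmk:lift} and Proposition \ref{prop:tower} to the normalization of this surface. We may then assume that there is a surjection $\pi:X\to B$ with $\pi f=g\pi$.

Since $V_j^2>0$, each $C_j$ dominates $B$. Thus $B=\P^1$, and $\deg g=d$. For the rest of this proof, the notation of Section \ref{sec:fields} refers to $(B,g)$.

Embed the fields $F_j=k(C_j)$ in $\overline L$ compatibly, with $L_j\subset F_j$. As $C_j$ is rational, $\kappa(F_j)<0$. Since $F_jL_i\subset F_i$ for $i\geq j$, we get $\delta(F_j)=0$. So $F_j\subset\Lambda$.

\step{Case I} \emph{$g$ is parabolic.}
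The Galois closure of $F_j/F_0$ lies in $\Lambda$. It therefore has $\kappa\leq0$, that is, genus at most one. This contradicts Lemma \ref{lem:closure}.

\step{Case II} \emph{$g$ is not parabolic.}
For $L_0\subset M\subset N_0$ we have $\kappa(M)\geq-2/[M:L_0]$. By Lemma \ref{lem:par}(i), $N_0/L_0$ is finite, and so is $\Lambda/L_\infty$. Choose $i$ with $\bigcup F_j=F_iL_\infty$. Then choose $i'\geq i$ such that $F_iL_{i'}$ and $L_\infty$ are linearly disjoint over $L_{i'}$.

Let $\psi:C'\to B$ be the cover given by $F_iL_{i'}/L_{i'}$. The curves $C'\times_{\psi,g^n}B$ are irreducible, and their normalizations form a tower over $K$ that is cofinal with $(C_j)$.

Choose a periodic point $b$ of $g$, of period $r$, which has nonzero multiplier and is not a branch point of $\psi$. For almost all $v$ the multiplier is a $v$-adic unit. For large $E$, a small disc around $b$ in $B(E)$ is then mapped bijectively onto itself by $g^r$, and it lifts to an open subset of $C'(E)$ on which $\psi$ is \'etale. Every point of this subset lifts to a smooth $E$-point of each $C'\times_{\psi,g^{rn}}B$. This contradicts Proposition \ref{prop:tower}(iv).
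\end{proof}

\begin{lem}\label{lem:finite}
The extension $N_0/L_0$ is finite.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:notpar} and \ref{lem:par}(i), $\kappa(M)$ is bounded above by a negative constant for $L_0\subset M\subset N_0$. By Theorem \ref{thm:mm}, there is a $b$ such that each corresponding cover of $X$ carries a one-parameter family of curves of degree at most $b$.

Suppose that $N_0/L_0$ is infinite. Choose such a cover $\pi:Z\to X$, with field $M$, on which $H^2>4d^2b^2$. Let $\Gamma,\Gamma'$ be general members of two families of curves of degree at most $db$ on $Z$. Their strict transforms on a resolution are nef, and the Hodge index theorem gives $(\Gamma+\Gamma')^2<1$ there. So $\Gamma\cdot\Gamma'=0$, and the two families coincide. Thus $Z$ carries exactly one such family.

The field $M\sigma^{-1}(M)$ lies in $N_0$. Its cover $Z'$ has two finite maps $\alpha,\beta:Z'\to Z$ with $\pi\beta=f\pi\alpha$, $\alpha^*H=H$ and $\beta^*H\equiv dH$. Both send a family of curves of degree at most $b$ on $Z'$ to the unique family on $Z$. The image of this family in $X$ is therefore a web preserved by $f$, contrary to Lemma \ref{lem:noweb}.
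\end{proof}

Since $\sigma^{-1}N_0\subset N_0$, the map $f$ lifts to the cover given by $N_0$. The lift is bad by Remark \ref{rmk:lift}. Its tower of fields is $(N_i)$. For $M\subset\overline L$ we have $\kappa(ML_i)\leq\kappa(MN_i)\leq\delta(M)$, so the lift has the same field $\Lambda=\bigcup N_i$. Applying Proposition \ref{prop:tower} and the lemmas above to the lift, we may assume from now on that
\begin{equation}\label{eq:standing}
\Lambda=L_\infty\qquad\text{and}\qquad N_0\subset L_m\ \text{ for some }m\geq1.
\end{equation}

\begin{defn}
For a cover $Z\to X$, let $\J(Z,\gamma)$ be the set of $j$ such that some curve of $Z$ above $V_j$ has genus at most $\gamma$. The cover is \emph{admissible} if this set has positive upper density for some $\gamma$. The \emph{pullback} $f^{n*}Z$ is the normalization of $Z\times_{X,f^n}X$.
\end{defn}

\begin{rmk}\label{rmk:adm}
Only finitely many $V_j$ lie in the branch locus of a given cover. Apart from these, Lemma \ref{lem:cast} gives two rules, with $\gamma'$ independent of $j$.
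\begin{enumerate}
\item[(i)] If $j\in\J(Z,\gamma)$, then $j+n\in\J(Z',\gamma')$ for some component $Z'$ of $f^{n*}Z$.
\item[(ii)] If $j\in\J(Z_1,\gamma)\cap\J(Z_2,\gamma)$, then $j\in\J(Z',\gamma')$ for some component $Z'$ of the normalization of $Z_1\times_XZ_2$.
\end{enumerate}
We also use that if $\J$ has positive upper density and $n_0\geq1$, then $\J\cap(\J+n)$ has positive upper density for infinitely many positive multiples $n$ of $n_0$.
\end{rmk}

\begin{lem}\label{lem:gt}
No admissible cover is of general type.
\end{lem}

\begin{proof}
Let $Z$ be admissible and of general type. Repeated use of Remark \ref{rmk:adm} gives an admissible cover on which $f^n$ lifts to $Z$ for as many large values of $n$ as we wish. By Theorem \ref{thm:big}, we can arrange that a resolution of this cover has big cotangent bundle. But it contains curves of bounded genus and of degree at least $e_j$, for infinitely many $j$. This contradicts Theorem \ref{thm:bog}.
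\end{proof}

\begin{prop}\label{prop:split}
If $Z\to X$ is admissible, then some iterate of $f$ lifts to a morphism $X\to Z$.
\end{prop}

\begin{proof}
Replace $Z$ by an admissible component of some $f^{a*}Z$ that has the least possible degree $\nu$ over $X$. By Remark \ref{rmk:adm}(i), all the pullbacks $Z_i=f^{i*}Z$ are now irreducible. We must show that $\nu=1$.

Suppose $\nu>1$, and let $M=k(Z)\supset L_0$. Then $M\not\subset L_\infty$, so $\delta(M)>0$ by \eqref{eq:standing}. We will construct a web preserved by $f$. Implied constants below do not depend on $i$.

\step{Step I} \emph{Discriminants.}
Let $\D_i$ be the pushforward to $X$ of the ramification divisor of $Z_i\to X$. Its coefficients are less than $\nu$, and its degree is unbounded because $\delta(M)>0$.

The divisor $G_i=f^*\D_i-\D_{i+1}$ is supported on the critical curves of $f$. Its coefficient along such a curve $R$ is determined by the cycle type of the local monodromy of $Z_i$ around $f(R)$. This is the local monodromy of $Z$ around $f^{i+1}(R)$, raised to the ramification index of $f^i$ along $f(R)$. It is eventually trivial if $R$ is not preperiodic, and eventually periodic in $i$ otherwise.

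Replacing $Z$ by some $Z_i$, we may thus assume that the sequence $(G_i)$ is periodic. For a multiple $n$ of the period,
\begin{equation}\label{eq:disc}
\D_{i+n}-\D_i=f^{i*}\D',\qquad(\D_{i+n}-d^n\D_i)\cdot H=O(1),
\end{equation}
where $\D'=\D_n-\D_0\neq0$. Put $\D''=f^{n*}\D'-d^n\D'$. This divisor is nonzero, since otherwise the coefficients of the divisors $f^{an*}\D'$, $a\geq1$, would be unbounded.

\step{Step II} \emph{Choice of $n$.}
Let $\widetilde M$ be the Galois closure of $M/L_0$. The intersection of $\widetilde ML_\infty$ and $\sigma^n(\widetilde M)L_\infty$ has $\delta\leq d^{-n}\delta(\widetilde M)$. There are finitely many intermediate fields in $\widetilde ML_\infty/L_\infty$, and by \eqref{eq:standing} only $L_\infty$ has $\delta=0$. So for large $n$ these two Galois extensions of $L_\infty$ are linearly disjoint.

Hence, for large $n$, the normalization $Z'_i$ of $Z_i\times_XZ_{i+n}$ is irreducible for every $i\geq0$. By Remark \ref{rmk:adm}, we can fix a large multiple $n$ of the period such that all the $Z'_i$ are admissible. By Lemma \ref{lem:gt}, none of them is of general type.

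\step{Step III} \emph{Almost proportional nef divisors.}
Fix a finite map $X\to\P^2$ given by sections of $H$. For a cover of $X$ with minimal resolution $S$, the ramification divisor $P\sim K_S+3H$ of $S\to\P^2$ is effective. It is also nef. Otherwise the cone theorem gives a curve $\Gamma$ with $P\cdot\Gamma<0$ and $-K_S\cdot\Gamma\leq3$. Then $H\cdot\Gamma=0$ and $K_S\cdot\Gamma<0$, which contradicts minimality.

Let $P_i$ and $P'_i$ be these divisors for $Z_i$ and $Z'_i$. Since $P'_i-3H$ is not big, Siu's inequality gives $P_i'^2\leq6P'_i\cdot H=O(d^i)$. On a high smooth model of $Z'_i$, the ramification divisor over $\P^2$ has volume $P_i'^2$ and dominates the pullbacks of $P_i$ and $P_{i+n}$. Hence $(P_i+P_{i+n})^2\leq4P_i'^2$, and $P_i\cdot P_{i+n}=O(d^i)$.

Take a smooth blow-up $\widehat X$ of $X$ whose normalization in $k(Z_i)$ dominates the minimal resolution of $Z_i$. Pull $P_i$ back to this normalization and push it forward to $\widehat X$. The result is a nef and effective divisor $Q_i$, and its formation commutes with further blow-ups. We always take $\widehat X$ high enough for the finitely many indices in a formula.

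The pushforward of $Q_i$ to $X$ is $\D_i$ plus a divisor independent of $i$. As $Z'_i$ is irreducible, the projection formula gives $Q_i\cdot Q_{i+n}=P_i\cdot P_{i+n}=O(d^i)$.

Put $U_i=Q_{i+n}-d^nQ_i$. Then $-U_i^2\leq2d^nQ_i\cdot Q_{i+n}=O(d^i)$, and $U_i\cdot H=O(1)$ by \eqref{eq:disc}. So $\|U_i\|=O(d^{i/2})$, while $\|Q_i\|=O(d^i)$. Expanding in terms of the $U$'s, we obtain
\begin{equation}\label{eq:QQ}
Q_{i+an}\cdot Q_{i+a'n}=O(d^{3i/2})\qquad(0\leq a,a'\leq3).
\end{equation}

\step{Step IV} \emph{An invariant pencil.}
By \eqref{eq:disc}, the divisor
$$\Theta_i=U_{i+n}-U_i=Q_{i+2n}-(d^n+1)Q_{i+n}+d^nQ_i$$
pushes forward to $f^{i*}\D''$ on $X$. So $\Theta_i$ is the sum of the Mumford pullback of $f^{i*}\D''$ and an exceptional divisor $\E_i$. These two summands are orthogonal, and therefore
$$d^{2i}\|\D''\|^2+\|\E_i\|^2=\|\Theta_i\|^2=O(d^i).$$
Thus $\D''\equiv0$ and $\|\E_i\|=O(d^{i/2})$. Write $\E_i=\E_i^+-\E_i^-$ with effective divisors having no common component. Since $\E_i^+\cdot\E_i^-\geq0$, we have $\|\E_i^-\|\leq\|\E_i\|$.

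The Albanese map of a resolution of $X$ contracts the rational curves $V_j$. These have unbounded degree, so the map is constant. Hence $b\D''=\dv\varphi$ for some integer $b\geq1$ and some nonconstant $\varphi\in k(X)$.

Let $A_i$ be the divisor of zeros of $\varphi\circ f^i$ on a blow-up where this function is a morphism to $\P^1$. Then $A_i$ is nef and $\|A_i\|=O(d^i)$. From $\dv(\varphi\circ f^i)=b(\Theta_i-\E_i)$ we get
$$A_i\leq b\,(Q_{i+2n}+d^nQ_i+\E_i^-).$$
Intersect this inequality with the nef divisor $A_{i+n}$, and intersect the same inequality for $i+n$ with the nef divisors $Q_{i+2n}$ and $Q_i$. With \eqref{eq:QQ}, this gives $A_i\cdot A_{i+n}=O(d^{3i/2})$.

On the other hand, $A_i\cdot A_{i+n}=d^{2i}A_0\cdot A_n$. So $A_0\cdot A_n=0$, which means that $\varphi$ and $\varphi\circ f^n$ are algebraically dependent. The components of the fibres of $\varphi$ then form a web preserved by $f$. This contradicts Lemma \ref{lem:noweb}.
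\end{proof}

We now study the group $\T=\bigcup_{i\in\Z}\Aut(L_\infty/L_i)$, which is normalized by $\sigma$.

\begin{lem}\label{lem:infinite}
The orbit $\T\xi_0\subset X(L_\infty)$ is infinite.
\end{lem}

\begin{proof}
Each map $C_{j+1}\to C_j$ has degree at most $d^2$. By Proposition \ref{prop:tower}(i), the degree is at least two for a set of $j$ of positive density.

Fix $l\geq1$. For each such $j$, the fibre product $V_{j+l}\times_{V_j}V_{j+l}$ contains a curve on which $f^{l-1}(x)\neq f^{l-1}(x')$ generically. Its genus is bounded in terms of $l$, by Lemma \ref{lem:cast}. For large $j$, the first projection of
$$\{(x,x')\in X\times X:f^l(x)=f^l(x')\}$$
is \'etale at the generic point of this curve. So this surface has a component, not contained in $\{f^{l-1}(x)=f^{l-1}(x')\}$, whose normalization is an admissible cover via the first projection.

By Proposition \ref{prop:split}, there are an integer $a$ and a morphism $u:X\to X$ with $f^lu=f^{l+a}$ and $f^{l-1}u\neq f^{l-1+a}$. The point $u(\xi_{l+a})$ therefore belongs to the finite set
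$$\{\eta\in X(L_\infty):f^l(\eta)=\xi_0,\ f^{l-1}(\eta)\neq\xi_1\}.$$
These nonempty sets form an inverse system under $f$. A compatible sequence $(\eta_l)$ defines an $L_0$-embedding $\tau:L_\infty\to L_\infty$ by $\xi_l\mapsto\eta_l$. As $L_\infty/L_0$ is algebraic, $\tau$ is an automorphism.

The element $\sigma^{-l}\tau\sigma^l\in\T$ fixes $\xi_{-l}$ and moves $\xi_{1-l}$. So these elements, for $l\geq1$, send $\xi_0$ to distinct points.
\end{proof}

\begin{lem}\label{lem:depth}
There is an integer $c\geq0$ such that $\tau L_i\subset L_{i+c}$ for all $\tau\in\T$ and all $i\in\Z$.
\end{lem}

\begin{proof}
Let $m$ be as in \eqref{eq:standing}. Choose $\epsilon>0$ smaller than every nonzero value of $\delta$ on the conjugates of $L_m$ over $L_0$. Choose $c\geq0$ with $d^{-c}|\kappa(L_0)|\leq\epsilon$.

Fix $\tau\in\T$ and extend it to $\overline L$. The inclusion is clear for very negative $i$. We assume it for $i$ and prove it for $i+m$.

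Put $M=L_{i+c}\,\tau(L_{i+m})\subset\Lambda$, and let $g\in\Gal(\overline L/L_{i+c})$. By \eqref{eq:delta},
$$\delta(gM)\leq\kappa(gM)-\kappa(L_{i+c})=\kappa(M)-\kappa(L_{i+c})\leq\epsilon d^{-i}.$$
Since $g$ fixes $\tau L_i$, the field $g\tau L_{i+m}$ is the image under $\tau\sigma^i$ of a conjugate of $L_m$ over $L_0$. So its $\delta$ is either zero or greater than $\epsilon d^{-i}$. It is contained in $gM$, so its $\delta$ is zero.

Thus $gM\subset\Lambda$ for all $g$. Hence $M\subset N_{i+c}\subset L_{i+m+c}$.
\end{proof}

It remains to derive a contradiction from the last two lemmas.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that a bad pair exists. As explained above, we may assume the conclusion of Proposition \ref{prop:tower} and \eqref{eq:standing}.

Let $M$ be the compositum of the fields $\tau L_0$, $\tau\in\T$. By Lemma \ref{lem:depth}, $M$ is finite over $L_0$. Let $Z\to X$ be the corresponding cover. All the fields $\sigma^iM$ are stable under $\T$, and $\sigma^{-1}M\subset M$. So $f$ lifts to an endomorphism $f_Z$ of $Z$, and $(Z,f_Z)$ is bad.

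Each $\tau\in\T$ fixes some $L_{-l}$ pointwise, so it acts on $Z$ as a deck transformation of $Z\to X\xrightarrow{f^l}X$. In particular it fixes the numerical class of $H$. The automorphisms of $Z$ with this property form an algebraic group of finite type. The image of $\T$ in it is infinite by Lemma \ref{lem:infinite}. Let $G\neq1$ be the identity component of its Zariski closure.

Let $\mathcal R$ be the set of curves along which some iterate of $f_Z$ ramifies. The ramification divisor of $f_Z^a$ is that of $M/\sigma^{-a}M$, so it is invariant under $\T$. Hence every curve in $\mathcal R$ is invariant under $G$.

\step{Case I} \emph{$\mathcal R$ is finite.}
Its union $R$ satisfies $f_Z^{-1}(R)\subset R$. By Lemma \ref{lem:par}(ii), every polarized iterate of $f_Z$ is parabolic. This contradicts Proposition \ref{prop:tower} and Lemma \ref{lem:notpar}, applied to $(Z,f_Z)$.

\step{Case II} \emph{$\mathcal R$ is infinite.}
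Then $G$ has no open orbit, so its general orbits are curves. By Rosenlicht's theorem on generic quotients, their closures form a one-parameter family, and this family contains all but finitely many curves of $\mathcal R$.

The map $f_Z$ sends a curve of $\mathcal R$ to a curve of $\mathcal R$, unless $f_Z$ itself ramifies along it. The same holds for each iterate. So every iterate of $f_Z$ preserves a web. This contradicts Proposition \ref{prop:tower} and Lemma \ref{lem:noweb}, applied to $(Z,f_Z)$.

\smallskip
Hence there is no bad pair, and the theorem is proved.
\end{proof}

\end{document}
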